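\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=150mm,top=30mm,bottom=30mm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mV}{\mathcal{V}}

\begin{document}

\title{Scattering without repulsivity: the sharp criterion for the quintic-septic-nonic NLS on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional nonlinear Schr\"odinger equation with quintic, septic and nonic terms and arbitrary real coefficients. We prove that all $H^1$-solutions scatter if and only if the equation has no soliton, that is, if and only if the potential energy is non-negative. This covers equations which violate the repulsivity condition behind the known Morawetz estimates, with no restriction on the mass, the energy or the symmetry of the data. When solitons exist, we show that the infimum of their masses is the sharp scattering threshold. Finally, for general nonlinearities we give an explicit amount by which repulsivity may fail.
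\end{abstract}

\section{Introduction and main results}
This paper concerns the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS0}
i\pt_t u+\pt_x^2u=f(|u|^2)u\quad\text{in $\R\times\R$},
\end{equation}
where $f:[0,\infty)\to\R$ is smooth and $f(0)=0$. In optics, $f$ describes how the refractive index depends on the intensity. In the hydrodynamic picture, \eqref{NLS0} governs a quantum fluid of density $|u|^2$ whose potential energy density and pressure are
\begin{equation*}
G(s):=\int_0^sf(\sigma)\,d\sigma,\qquad P(s):=sf(s)-G(s).
\end{equation*}

A basic problem is to decide for which $f$ \emph{every} finite energy solution scatters. The classical results are due to Lin and Strauss \cite{LinStrauss} and Ginibre and Velo \cite{GinibreVelo} in dimensions $d\geq3$, and to Nakanishi \cite{Nakanishi1,Nakanishi2} for $d=1,2$. Proofs by interaction Morawetz estimates were given later in \cite{TVZcombined,CHVZ,CGT,PlanchonVega}. Apart from growth conditions on $f$ at zero and at infinity, the results for arbitrary data in these works all need the \emph{repulsivity condition}
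\begin{equation}\label{R}
P(s)\geq0\quad\text{for all $s\geq 0$},
\end{equation}
which gives a sign to the nonlinear term in the Morawetz identity. On the other hand, if $G$ takes a negative value, then \eqref{NLS0} has a \emph{soliton}, namely a solution $e^{i\omega t}\phi(x)$ with $\omega\in\R$ and $\phi\in H^1(\R)\setminus\{0\}$; see \cite{BerestyckiLions}. A necessary condition for all solutions to scatter is therefore
\begin{equation}\label{N}
G(s)\geq0\quad\text{for all $s\geq0$}.
\end{equation}
Since $(G(s)/s)'=P(s)/s^2$, condition \eqref{R} implies \eqref{N}, but the converse is false. The soliton resolution conjecture predicts that \eqref{N} is the correct condition. However, we know of no nonlinearity violating \eqref{R} for which all $H^1$-solutions have been shown to scatter. The difficulty is easy to see. If $P(s)<0$, then a plateau of density $s$ and length $\ell$ has virial
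\begin{equation}\label{virial}
\mK(u):=\int_\R|\pt_xu|^2+\frac12P(|u|^2)\,dx=\frac{\ell}{2}P(s)+O(1),
\end{equation}
which tends to $-\infty$ with $\ell$. The concentration compactness method of Kenig and Merle \cite{KenigMerle} avoids such states by a restriction on the conserved quantities, and here no restriction is allowed.

We close the gap between \eqref{R} and \eqref{N} for the equation
\begin{equation}\label{NLS}
i\pt_t u+\pt_x^2u=\mu_1|u|^4u+\mu_2|u|^6u+\mu_3|u|^8u\quad\text{in $\R\times\R$}.
\end{equation}
A cubic term is long range in one dimension and has to be absent for scattering to hold. Moreover, \eqref{R} and \eqref{N} are equivalent for a sum of two powers. Thus \eqref{NLS} is the polynomial equation of lowest degree for which the question arises.

\begin{theorem}\label{thm1}
Let $\mu_1,\mu_2,\mu_3\in\R$. The following statements are equivalent:
\begin{itemize}
\item[(i)] For every $u_0\in H^1(\R)$, the solution of \eqref{NLS} with $u(0)=u_0$ is global and scatters.
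\item[(ii)] Equation \eqref{NLS} has no soliton.
\item[(iii)] Condition \eqref{N} holds, that is, $\mu_1\geq0$, $\mu_3\geq0$ and $\mu_2\geq-8\sqrt{\mu_1\mu_3/15}$.
\end{itemize}
\end{theorem}

The equations in Theorem \ref{thm1} which satisfy \eqref{N} but not \eqref{R} are those with $\mu_1,\mu_3>0>\mu_2$ and
\begin{equation*}
\frac{512}{135}\,\mu_1\mu_3<\mu_2^2\leq\frac{64}{15}\,\mu_1\mu_3.
\end{equation*}
The right endpoint is included. There $G$ has a double zero at a positive density, and \eqref{NLS} has a stationary front which connects this density to the vacuum. Two such fronts, placed far apart and cut off far away, form an almost stationary droplet. Theorem \ref{thm1} says that all these droplets eventually disperse.

Solitons remain the first obstruction to scattering when \eqref{N} fails. Define
\begin{equation*}
M_*:=\inf\{\|\phi\|_2^2:\ e^{i\omega t}\phi\text{ is a soliton of \eqref{NLS} for some $\omega$}\}\in[0,\infty],
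\end{equation*}
with $\inf\emptyset=\infty$.

\begin{theorem}\label{thm2}
Let $\mu_1,\mu_2,\mu_3\in\R$ and let $u_0\in H^1(\R)$ satisfy $\|u_0\|_2^2<M_*$. Then the corresponding solution of \eqref{NLS} is global and scatters. Consequently, $M_*$ is the infimum of the masses of all non-scattering solutions.
\end{theorem}

Theorem \ref{thm2} should be compared with the work of Killip, Oh, Pocovnicu and Visan \cite{KOPV} on the 3D cubic-quintic NLS, where a focusing term also competes with a higher order defocusing one. They proved scattering in the region of the mass-energy plane where the virial is positive. Killip, Murphy and Visan \cite{KMV} enlarged this region slightly by a compactness argument. For \eqref{NLS} with $\mu_2<0<\mu_3$ and $M_*<\infty$, the virial already takes negative values below the mass $M_*$ (Remark \ref{rem virial}), so Theorem \ref{thm2} goes beyond the virial threshold and reaches the solitons.

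Our last result concerns general nonlinearities. It allows the pressure to be negative on any compact range of positive densities, by an amount which does not depend on the solution.

\begin{theorem}\label{thm3}
Suppose that there are $\delta>0$ and $0<s_1<s_2$ such that
\begin{equation}\label{general cond}
P(s)\geq\delta s^3\quad\text{for $s\notin[s_1,s_2]$},\qquad P(s)\geq-\frac{\delta s_1^6}{3s_2^3}\quad\text{for $s\in[s_1,s_2]$}.
\end{equation}
Then every $H^1$-solution $u$ of \eqref{NLS0} is global and $\|u(t)\|_\infty\to0$ as $t\to\pm\infty$. If in addition $f'(0)=0$, then $u$ scatters.
\end{theorem}

\begin{remark}
The sharpness in Theorems \ref{thm1} and \ref{thm2} comes from an algebraic identity which is specific to \eqref{NLS}. We do not decide whether \eqref{N} is sufficient for every short range nonlinearity, and our method is one-dimensional.
\end{remark}

\subsubsection*{Roadmap for the proofs}
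Let $\rho=|u|^2$ and let $m(t,x)=\int_{-\infty}^x\rho(t,y)\,dy$ be the mass to the left of $x$. We use the action
\begin{equation*}
\int_\R\Gamma(m)\,\mathrm{Im}(\bar u\,\pt_xu)\,dx.
\end{equation*}
For affine $\Gamma$ this is the interaction Morawetz action of Planchon and Vega \cite{PlanchonVega} and of Colliander, Grillakis and Tzirakis \cite{CGT}. The mass coordinate $m$ is classical in gas dynamics, and was applied to sharp inequalities on the line by Benguria and Loss \cite{BenguriaLoss}. Virial weights which depend nonlinearly on $m$, together with a completion of squares in this coordinate, were recently used by Zhang, Liu and Li \cite{ZLL} for the mass-critical generalized KdV equation.

For every $\Gamma$, the time derivative of the action is a functional $\mQ_g$ of $\rho$ alone, where $g=\Gamma'$. An exponential weight $g$ gives the edge of a droplet as much influence as its whole interior, however long the droplet is. At the endpoint of Theorem \ref{thm1} the fronts solve an equation of the form $\pt_x\rho=k\rho^2-b\rho^3$, and our main observation is the identity
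\begin{equation*}
\mQ_{e^{-km}}(u)=\int_\R e^{-km}\big(\pt_x\rho-k\rho^2+b\rho^3\big)^2\,dx.
\end{equation*}
It resembles Bogomol'nyi's decomposition of the energy \cite{Bogomolnyi}, but it holds for the Morawetz derivative. Adding its mirror image gives $\pt_x\rho\in L^2_{t,x}$. For Theorem \ref{thm2} we build $g$ from the linearization at a soliton of least mass. Once the space-time bound is known, we follow Tao, Visan and Zhang \cite{TVZcombined} and treat the equation as a perturbation of the mass-critical NLS, to which Dodson's theorems \cite{Dodson1,Dodson2} apply.

\subsubsection*{Outline of the paper}
Section \ref{sec prelim} recalls the results we need from the literature. The weights are constructed in Section \ref{sec var}. Section \ref{sec morawetz} contains the Morawetz estimate, and Section \ref{sec proofs} the proofs of Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in Section \ref{sec general}. Appendix \ref{app} gives the elementary facts about soliton masses used along the way.

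\subsection{Notation and definitions}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C>0$, and $\|\cdot\|_p$ for the norm of $L^p(\R)$. The space $L^p(I\times\R)$ is denoted by $L^p_{t,x}(I)$. The mass and the energy are
\begin{equation*}
\mM(v):=\|v\|_2^2,\qquad\mH(v):=\frac12\int_\R|\pt_xv|^2+G(|v|^2)\,dx.
\end{equation*}
For \eqref{NLS} we set $c_1:=\frac43\mu_1$, $c_2:=\mu_2$, $c_3:=\frac45\mu_3$, so that
\begin{equation}\label{W}
W(s):=\frac{4G(s)}{s}=c_1s^2+c_2s^3+c_3s^4,\qquad sP(s)=\frac12c_1s^4+\frac34c_2s^5+c_3s^6.
\end{equation}
Given $v\in H^1(\R)$ with $\mM(v)=M$, we always write
\begin{equation*}
\rho:=|v|^2,\qquad m(x):=\int_{-\infty}^x\rho(y)\,dy\in[0,M].
\end{equation*}
For $g\in C^2([0,M])$ we define
\begin{equation}\label{def Q}
\mQ_g(v):=\int_\R g(m)\big((\pt_x\rho)^2+\rho P(\rho)\big)-\frac16g''(m)\rho^4\,dx.
\end{equation}
This expression is linear in $g$. Inside integrals over $x$, functions on $[0,M]$ are understood to be evaluated at $m(x)$. Since $\pt_xm=\rho$, integration by parts gives
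\begin{equation}\label{ibp}
\int_\R h\,\rho^n\pt_x\rho\,dx=-\frac1{n+1}\int_\R h'\rho^{n+2}\,dx\qquad\text{for $h\in C^1([0,M])$, $n\geq1$}.
\end{equation}

\begin{definition}[Coercive weight]
A function $g\in C^2([0,M])$ is a coercive weight for the mass $M>0$ if there is $c>0$ such that $\mQ_g(v)\geq c\|\pt_x\rho\|_2^2$ for all $v\in H^1(\R)$ with $\mM(v)=M$.
\end{definition}

\begin{definition}[Scattering]
A global solution $u$ scatters if there are $u_\pm\in H^1(\R)$ with $\|u(t)-e^{it\pt_x^2}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
\end{definition}

\section{Auxiliary preliminaries}\label{sec prelim}
The local theory is standard, because $v\mapsto f(|v|^2)v$ is locally Lipschitz on $H^n(\R)$ for every integer $n\geq1$; see \cite{Cazenave}.

\begin{lemma}[Local well-posedness]\label{lwp}
For $u_0\in H^1(\R)$ there is a unique maximal solution $u\in C(I_{\max};H^1(\R))$ of \eqref{NLS0} with $u(0)=u_0$. It conserves $\mM$ and $\mH$, and it is global if it is bounded in $H^1$. On compact subintervals of $I_{\max}$ it depends continuously on $u_0$ in $H^1$. If $u_0\in H^n(\R)$ with $n\geq 1$, then $u\in C(I_{\max};H^n(\R))$.
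\end{lemma}

We also use the Strichartz estimate \cite{Cazenave}: for $t_0\in I$,
\begin{equation}\label{strichartz}
\sup_{t\in I}\|w(t)\|_2+\|w\|_{L^6_{t,x}(I)}\lesssim\|w(t_0)\|_2+\|(i\pt_t+\pt_x^2)w\|_{L^{6/5}_{t,x}(I)}.
\end{equation}
The next two results concern the mass-critical equation
\begin{equation}\label{critical}
i\pt_tv+\pt_x^2v=\mu_1|v|^4v.
\end{equation}
If $\mu_1<0$, its ground state has mass $\frac{\sqrt3\pi}{2\sqrt{-\mu_1}}=\frac{\pi}{\sqrt{-c_1}}$. We state Dodson's theorems with a bound depending only on the mass; this form is equivalent to scattering by \cite{TVZminimal}.

\begin{theorem}[\cite{Dodson1,Dodson2}]\label{dodson}
Let $M>0$. If $\mu_1<0$, assume that $M<\pi/\sqrt{-c_1}$. Then there is $C_0=C_0(M,\mu_1)$ such that every $L^2$-solution $v$ of \eqref{critical} with mass $M$ is global and satisfies $\|v\|_{L^6_{t,x}(\R)}\leq C_0$.
\end{theorem}

\begin{lemma}[Stability, \cite{TVZminimal}]\label{stability}
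For every $A>0$ there is $\varepsilon=\varepsilon(A,\mu_1)>0$ with the following property. Let $I\ni t_0$ be a compact interval and let $w\in C(I;L^2(\R))$ solve $i\pt_tw+\pt_x^2w=\mu_1|w|^4w+e$, where
\begin{equation*}
\sup_{t\in I}\|w(t)\|_2+\|w\|_{L^6_{t,x}(I)}\leq A,\qquad\|e\|_{L^{6/5}_{t,x}(I)}\leq\varepsilon.
\end{equation*}
Then the solution $v$ of \eqref{critical} with $v(t_0)=w(t_0)$ exists on $I$ and $\|v-w\|_{L^6_{t,x}(I)}\leq1$.
\end{lemma}

We finally recall how solitons of \eqref{NLS} are obtained. We call $s>0$ \emph{admissible} if $W'(s)<0$ and $W(\sigma)>W(s)$ for all $\sigma\in[0,s)$.

\begin{lemma}[Solitons]\label{solitons}
If $s$ is admissible, then \eqref{NLS} has a soliton of mass
\begin{equation}\label{def L}
L(s):=2\int_0^s\frac{d\sigma}{\sqrt{W(\sigma)-W(s)}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega=-W(s)/4>0$ and solve $\phi''=\omega\phi+f(\phi^2)\phi$ with $\phi(0)=\sqrt s$, $\phi'(0)=0$. The first integral is $4(\phi')^2=\phi^2(W(\phi^2)-W(s))$. Hence $\phi$ is even and positive, and it decreases exponentially to zero on $(0,\infty)$; see \cite{BerestyckiLions}. The density $\rho=\phi^2$ satisfies $|\rho'|=\rho\sqrt{W(\rho)-W(s)}$, which gives \eqref{def L}.
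\end{proof}

\section{Variational estimates}\label{sec var}
In this section $f$ is the polynomial nonlinearity of \eqref{NLS}. All our weights come from the following identity.

\begin{lemma}\label{square}
Let $g\in C^2([0,M])$ be positive, let $\alpha:=-g'/g$, and let $\beta\in C^1([0,M])$ be arbitrary. Then for all $v\in H^1(\R)$ with $\mM(v)=M$,
\begin{equation}\label{square id}
\mQ_g(v)=\int_\R g\Big(\big(\pt_x\rho-\alpha\rho^2+\beta\rho^3\big)^2+\rho^4\big(q_0+q_1\rho+q_2\rho^2\big)\Big)\,dx,
\end{equation}
where
\begin{equation}\label{def q}
q_0=\frac12\big(c_1-\alpha'-\alpha^2\big),\qquad q_1=\frac14\big(3c_2+2\beta'+6\alpha\beta\big),\qquad q_2=c_3-\beta^2.
\end{equation}
\end{lemma}

\begin{proof}
We expand the square and apply \eqref{ibp} to the two terms which are linear in $\pt_x\rho$. Since $g\alpha=-g'$, this gives
\begin{equation*}
\int_\R g\big(\pt_x\rho-\alpha\rho^2+\beta\rho^3\big)^2dx
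=\int_\R g(\pt_x\rho)^2-\frac23g''\rho^4-\frac12(g\beta)'\rho^5+g\rho^4(\alpha-\beta\rho)^2\,dx.
\end{equation*}
Subtract this from \eqref{def Q} and use \eqref{W}. The coefficients of $\rho^4$, $\rho^5$, $\rho^6$ in the difference are
\begin{equation*}
\frac12c_1g+\frac12g''-\alpha^2g,\qquad\frac34c_2g+\frac12(g\beta)'+2\alpha\beta g,\qquad(c_3-\beta^2)g.
\end{equation*}
They equal $gq_0$, $gq_1$, $gq_2$, because $g''=(\alpha^2-\alpha')g$ and $(g\beta)'=(\beta'-\alpha\beta)g$.
\end{proof}

Constant $\alpha$ and $\beta$ give the weight needed for Theorem \ref{thm1}.

\begin{lemma}\label{weight1}
Assume that $c_1,c_3\geq0$ and $c_2\geq-2\sqrt{c_1c_3}$. Then there is a coercive weight for every $M>0$.
\end{lemma}

\begin{proof}
Put $k=\sqrt{c_1}$, $b=\sqrt{c_3}$ and $g_\pm(m)=e^{\mp k(m-M/2)}$. Apply Lemma \ref{square} to $g_\pm$, for which $\alpha=\pm k$, with $\beta=\pm b$. Then $q_0=q_2=0$ and $q_1=\frac34(c_2+2kb)\geq0$. Since $g_\pm\geq e^{-kM/2}$, we obtain
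\begin{equation*}
\mQ_{g_\pm}(v)\geq e^{-kM/2}\int_\R\big(\pt_x\rho\mp(k\rho^2-b\rho^3)\big)^2\,dx.
\end{equation*}
Adding the two inequalities yields $\mQ_{g_++g_-}(v)\geq2e^{-kM/2}\|\pt_x\rho\|_2^2$.
\end{proof}

The rest of this section is needed only for Theorem \ref{thm2}. We begin with the case where the quintic term is the only focusing one.

\begin{lemma}\label{weight2}
Assume that $c_1<0$ and $c_2,c_3\geq0$. Then there is a coercive weight for every $M\in(0,\pi/\sqrt{-c_1})$.
\end{lemma}

\begin{proof}
Choose $\kappa$ with $\sqrt{-c_1}<\kappa<\pi/M$, and take $g(m)=1/\cos(\kappa(m-M/2))$ and $\beta=0$. Then $\alpha'+\alpha^2=-\kappa^2$, so $q_0=\frac12(c_1+\kappa^2)>0$ and $q_1,q_2\geq0$. As $\alpha$ is bounded, \eqref{square id} gives
\begin{equation*}
\mQ_g(v)\gtrsim\int_\R(\pt_x\rho-\alpha\rho^2)^2+\rho^4\,dx\gtrsim\|\pt_x\rho\|_2^2.\qedhere
\end{equation*}
\end{proof}

It remains to treat the regime
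\begin{equation}\label{competing}
c_2<0<c_3,\qquad c_2^2>4c_1c_3.
\end{equation}
By Proposition \ref{mass curve} (iii), the admissible values of $s$ then form an open interval, on which $L$ attains its minimum. We fix a minimizer $s_0$ and write $L_0:=L(s_0)$. The function $r$ in the next lemma is the density of the corresponding soliton, expressed in the mass coordinate.

\begin{lemma}\label{jacobi}
Assume \eqref{competing}. There are smooth functions $r,\psi$ on $[0,L_0]$, positive on $(0,L_0)$ and with simple zeros at both endpoints, such that
\begin{equation}\label{odes}
r''=\Big(c_1+\frac32c_2r+2c_3r^2\Big)r,\qquad\psi''=\big(c_1+3c_2r+6c_3r^2\big)\psi.
\end{equation}
Moreover, $r$ takes each value at most twice.
\end{lemma}

\begin{proof}
For admissible $s$, let $r(\cdot\,;s)$ solve $r''=\frac12W'(r)$ with $r(0)=0$ and $r'(0)=\sqrt{-W(s)}$. Then $(r')^2=W(r)-W(s)$. Hence $r$ increases to the value $s$, which it reaches at $m=L(s)/2$, and then returns symmetrically to zero at $m=L(s)$. In particular $r'$ has exactly one zero in $[0,L(s)]$, and $L$ is smooth by the implicit function theorem.

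Set $r=r(\cdot\,;s_0)$ and $\psi=\pt_sr(\cdot\,;s_0)$. They satisfy \eqref{odes}. We have $\psi(0)=0$, and $\psi'(0)>0$ because $W'(s_0)<0$. Differentiating $r(L(s);s)=0$ and using $L'(s_0)=0$ gives $\psi(L_0)=0$. The function $r'$ solves the same linear equation as $\psi$, and is independent of $\psi$ since $r'(0)\neq0$. If $\psi$ vanished in $(0,L_0)$, Sturm's separation theorem would produce two zeros of $r'$. Thus $\psi>0$ on $(0,L_0)$.
\end{proof}

On $(0,L_0)$ we now define
\begin{equation}\label{def weight}
y:=\frac{r'}r,\qquad z:=\frac{\psi'}\psi,\qquad g_0:=\frac{\psi}{r^2},\qquad\alpha:=-\frac{g_0'}{g_0}=2y-z,\qquad\beta:=\frac{y-z}{r}.
\end{equation}

\begin{lemma}\label{double root}
Assume \eqref{competing}. With the choice \eqref{def weight}, the coefficients \eqref{def q} satisfy
\begin{equation}\label{double root id}
q_0+q_1\rho+q_2\rho^2=(c_3-\beta^2)(\rho-r)^2\quad\text{for all $\rho\in\R$}.
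\end{equation}
Furthermore, $\beta^2<c_3$ on $(0,L_0)$.
\end{lemma}

\begin{proof}
By \eqref{odes},
\begin{equation}\label{riccati}
y'=c_1+\frac32c_2r+2c_3r^2-y^2,\qquad z'=c_1+3c_2r+6c_3r^2-z^2.
\end{equation}
It follows that $\alpha'+\alpha^2=c_1-2c_3r^2+2(y-z)^2$, that is, $q_0=(c_3-\beta^2)r^2$. Subtracting the equations in \eqref{riccati} and inserting $z=y-\beta r$, we find
\begin{equation}\label{beta ode}
\beta'=-\frac32c_2-4c_3r-3\beta y+\beta^2r.
\end{equation}
Since $\alpha=y+\beta r$, this gives $q_1=-2(c_3-\beta^2)r$, and \eqref{double root id} follows.

For the second claim we first note that $\beta\to0$ at both endpoints. Indeed, $\beta\psi r^2=\psi r'-\psi'r$ vanishes at $m=0$, and its derivative equals $-\psi r^2(\frac32c_2+4c_3r)=O(m^3)$. As $\psi r^2$ vanishes to exactly third order, $\beta=O(m)$. The same argument applies at $L_0$.

Put $b=\sqrt{c_3}$, $d=c_2/(2b)$ and $h=y+br+d$. Then \eqref{beta ode} can be written as
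\begin{equation}\label{gap ode}
(b-\beta)'=3bh+\big(r(b+\beta)-3y\big)(b-\beta).
\end{equation}
At a zero of $h$ we have $y=-(br+d)$, so that by \eqref{riccati} and \eqref{competing}
\begin{equation*}
h'=c_1+3bdr+2b^2r^2-(br+d)^2-br(br+d)=c_1-d^2<0.
\end{equation*}
Also, $h\to+\infty$ as $m\to0$ and $h\to-\infty$ as $m\to L_0$. Thus $h$ changes sign exactly once, from positive to negative. Let $E>0$ be an integrating factor for \eqref{gap ode}, so that $(E(b-\beta))'=3bEh$ on $(0,L_0)$. The function $E(b-\beta)$ first increases and then decreases, and it is positive near both endpoints. Hence $\beta<b$ on $(0,L_0)$. Finally, the pair $r(L_0-\cdot)$, $\psi(L_0-\cdot)$ also has the properties in Lemma \ref{jacobi}, and it produces the function $-\beta(L_0-\cdot)$ in place of $\beta$. Therefore $\beta>-b$ as well.
\end{proof}

\begin{lemma}\label{weight3}
Assume \eqref{competing}. Then there is a coercive weight for every $M\in(0,L_0)$.
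\end{lemma}

\begin{proof}
Fix $0<\theta_1<\theta_2<\theta_3<L_0-M$. For $n=1,2,3$ and $m\in[0,M]$, let $g_n,\alpha_n,\beta_n,r_n$ be the values of $g_0,\alpha,\beta,r$ at $m+\theta_n$. These functions are smooth on $[0,M]$, and $g_n$ and $c_3-\beta_n^2$ have positive lower bounds. Lemmas \ref{square} and \ref{double root} give, for $g=g_1+g_2+g_3$,
\begin{equation*}
\mQ_g(v)\gtrsim\int_\R\big(\pt_x\rho-\alpha_1\rho^2+\beta_1\rho^3\big)^2+\rho^4\sum_{n=1}^3(\rho-r_n)^2\,dx.
\end{equation*}
Since $r$ takes each value at most twice, $r_1,r_2,r_3$ are never all equal. By compactness of $[0,M]$ we therefore have $\sum_n(\rho-r_n)^2\gtrsim1+\rho^2$. The integrand then controls $\rho^4+\rho^6$, and hence also $(\pt_x\rho)^2$.
\end{proof}

\begin{remark}\label{rem virial}
Under \eqref{competing}, the virial $\mK$ from \eqref{virial} cannot replace $\mQ_g$. If $v>0$ has mass $L_0$ and we write $v^2=\varrho(m)$, then
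\begin{equation*}
\mK(v)=\int_0^{L_0}\frac14(\varrho')^2+\frac18\varrho W'(\varrho)\,dm.
\end{equation*}
This vanishes at $\varrho=r$, where its first variation is $\frac18r^2(3c_2+8c_3r)\not\equiv0$. A small compactly supported perturbation of $r$ thus makes $\mK$ negative. It stays negative after $v$ is multiplied by a constant slightly smaller than one.
\end{remark}

\section{The Morawetz estimate}\label{sec morawetz}
In this section $f$ is any smooth function with $f(0)=0$. For $g\in C^2([0,M])$ and $v\in H^1(\R)$ with $\mM(v)=M$ we define
\begin{equation*}
\mV_g(v):=\int_\R\Gamma(m)\,\mathrm{Im}(\bar v\,\pt_xv)\,dx,\qquad\Gamma(m):=\int_0^mg(\sigma)\,d\sigma.
\end{equation*}

\begin{lemma}\label{identity}
Let $u\in C([t_0,t_1];H^1(\R))$ be a solution of \eqref{NLS0} with mass $M>0$. Then
\begin{equation}\label{morawetz id}
\mV_g(u(t_1))-\mV_g(u(t_0))=\int_{t_0}^{t_1}\mQ_g(u(t))\,dt.
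\end{equation}
\end{lemma}

\begin{proof}
Both $\mV_g$ and $\mQ_g$ are continuous on $\{v\in H^1(\R):\mM(v)=M\}$. By Lemma \ref{lwp} we may approximate $u(t_0)$ by smooth data of the same mass, and so assume that $u\in C([t_0,t_1];H^4(\R))$. With $j=\mathrm{Im}(\bar u\,\pt_xu)$, the local conservation laws read
\begin{equation*}
\pt_t\rho+2\pt_xj=0,\qquad\pt_tj+\pt_x\Big(2|\pt_xu|^2-\frac12\pt_x^2\rho+P(\rho)\Big)=0.
\end{equation*}
In particular $\pt_tm=-2j$. Consequently
\begin{equation*}
\frac{d}{dt}\mV_g(u)=\int_\R g\Big(-2j^2+2\rho|\pt_xu|^2-\frac12\rho\,\pt_x^2\rho+\rho P(\rho)\Big)\,dx.
\end{equation*}
Since $\rho|\pt_xu|^2=|\bar u\,\pt_xu|^2=j^2+\frac14(\pt_x\rho)^2$, the first two terms in the bracket add up to $\frac12(\pt_x\rho)^2$. For the third one, integration by parts and \eqref{ibp} give
\begin{equation*}
-\frac12\int_\R g\rho\,\pt_x^2\rho\,dx=\frac12\int_\R g(\pt_x\rho)^2+g'\rho^2\pt_x\rho\,dx=\int_\R\frac12g(\pt_x\rho)^2-\frac16g''\rho^4\,dx.
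\end{equation*}
Hence $\frac{d}{dt}\mV_g(u)=\mQ_g(u)$.
\end{proof}

We never divided by $\rho$, so zeros of $u$ cause no difficulty.

\begin{lemma}\label{L8}
Let $u$ be a global solution of \eqref{NLS0} with mass $M>0$ which is bounded in $H^1$. Suppose that there is a coercive weight for $M$. Then $u\in L^8_{t,x}(\R)$, and $\|u(t)\|_\infty\to0$ as $t\to\pm\infty$.
\end{lemma}

\begin{proof}
We have $|\mV_g(u)|\leq\|\Gamma\|_\infty\|u\|_2\|\pt_xu\|_2$. Thus \eqref{morawetz id} and coercivity imply $\pt_x\rho\in L^2_{t,x}(\R)$. Moreover,
\begin{equation*}
\|\rho\|_\infty^{3/2}\leq\frac34\int_\R\rho^{1/2}|\pt_x\rho|\,dx\leq M^{1/2}\|\pt_x\rho\|_2.
\end{equation*}
Hence $\|u\|_8^8\leq M\|\rho\|_\infty^3\leq M^2\|\pt_x\rho\|_2^2$, which is integrable in time. By the equation, $\pt_tu$ is bounded in $H^{-1}$. Interpolation with the $H^1$-bound shows that $t\mapsto u(t)$ is uniformly continuous in $L^8$. Therefore $\|u(t)\|_8\to0$, and the Gagliardo-Nirenberg inequality gives the decay in $L^\infty$.
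\end{proof}

\section{Proof of the scattering results}\label{sec proofs}
We now pass from the $L^8_{t,x}$-bound to scattering, by the perturbative argument of \cite{TVZcombined}.

\begin{lemma}\label{scattering}
Let $f$ be smooth with $f(s)=\mu_1s^2+O(s^3)$ as $s\to0$. Let $u\in L^8_{t,x}(\R)$ be a global solution of \eqref{NLS0} which is bounded in $H^1$, and whose mass $M$ satisfies the hypothesis of Theorem \ref{dodson}. Then $u$ scatters.
\end{lemma}

\begin{proof}
We consider $t\to+\infty$; the other direction is symmetric. Implicit constants may depend on $\sup_t\|u(t)\|_{H^1}$, which also bounds $u$ in $L^\infty_{t,x}$. The function $u$ solves \eqref{critical} up to the error $e=(f(|u|^2)-\mu_1|u|^4)u$, and
\begin{equation*}
|e|^{6/5}\lesssim|u|^{42/5}\lesssim|u|^8.
\end{equation*}
Hence $e\in L^{6/5}_{t,x}(\R)$. Let $C_0$ be given by Theorem \ref{dodson}, and let $\varepsilon$ be given by Lemma \ref{stability} for $A=M^{1/2}+C_0+2$. Choose $T$ with $\|e\|_{L^{6/5}_{t,x}([T,\infty))}\leq\varepsilon$.

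The function $N(t):=\|u\|_{L^6_{t,x}([T,t])}$ is finite and continuous on $[T,\infty)$, and $N(T)=0$. Whenever $N(t)\leq C_0+2$, Lemma \ref{stability} and Theorem \ref{dodson} give $N(t)\leq C_0+1$. By continuity, $u\in L^6_{t,x}([T,\infty))$.

Next, $F:=f(|u|^2)u$ satisfies $|F|+|\pt_xF|\lesssim|u|^4(|u|+|\pt_xu|)$. For a compact interval $I=[T',t]$, the estimate \eqref{strichartz} first shows that $\pt_xu\in L^6_{t,x}(I)$, because $\pt_xF$ is bounded in $L^{6/5}_x$. It then gives
\begin{equation*}
\|\pt_xu\|_{L^6_{t,x}(I)}\lesssim1+\|u\|_{L^6_{t,x}(I)}^4\|\pt_xu\|_{L^6_{t,x}(I)}.
\end{equation*}
For large $T'$ the last term can be absorbed, uniformly in $t$. Thus $F$ and $\pt_xF$ belong to $L^{6/5}_{t,x}([T',\infty))$. By Duhamel's formula and \eqref{strichartz}, $e^{-it\pt_x^2}u(t)$ is Cauchy in $H^1$ as $t\to\infty$.
\end{proof}

If $W$ takes a negative value on $(0,\infty)$, then one of the following holds:
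\begin{itemize}
\item[(a)] $c_3<0$, or $c_3=0$ and $c_2<0$;
\item[(b)] $c_1<0$ and $c_2,c_3\geq0$;
\item[(c)] condition \eqref{competing}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm1}]
Free solutions with data in $H^1$ tend to zero in $L^\infty$, so solitons do not scatter. Hence (i) implies (ii). If (iii) fails, we are in one of the cases (a)--(c). In each of them Proposition \ref{mass curve} provides an admissible $s$, and Lemma \ref{solitons} a soliton. Hence (ii) implies (iii).

Assume (iii), which in terms of \eqref{W} says that $c_1,c_3\geq0$ and $c_2\geq-2\sqrt{c_1c_3}$. Let $u_0\neq0$. Since $G\geq0$, we have $\|\pt_xu(t)\|_2^2\leq2\mH(u_0)$, so $u$ is global and bounded in $H^1$. Lemmas \ref{weight1} and \ref{L8} give $u\in L^8_{t,x}(\R)$. As $\mu_1\geq0$, Lemma \ref{scattering} applies and $u$ scatters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{thm1} we may assume that one of (a)--(c) holds. In case (a), Proposition \ref{mass curve} (i) gives $M_*=0$, and there is nothing to prove. In the other cases let $0<M=\mM(u_0)<M_*$. If $c_1<0$, Proposition \ref{mass curve} (ii) shows that $M<\pi/\sqrt{-c_1}$. So $M$ satisfies the hypothesis of Theorem \ref{dodson}.

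In case (b) we have $G(s)\geq\frac14c_1s^3$. The sharp Gagliardo-Nirenberg inequality $\|v\|_6^6\leq\frac4{\pi^2}\|v\|_2^4\|\pt_xv\|_2^2$ from \cite{Weinstein} yields
\begin{equation*}
2\mH(u_0)\geq\Big(1+\frac{c_1M^2}{\pi^2}\Big)\|\pt_xu(t)\|_2^2,
\end{equation*}
where the constant is positive. A coercive weight is given by Lemma \ref{weight2}.

In case (c) the polynomial $W$ is bounded below, and $\|\pt_xu(t)\|_2^2\leq2\mH(u_0)-\frac14M\inf_{s\geq0} W$. Since $M<M_*\leq L_0$, a coercive weight is given by Lemma \ref{weight3}.

In both cases $u$ is global and bounded in $H^1$, and it scatters by Lemmas \ref{L8} and \ref{scattering}. The last assertion of the theorem follows because solitons do not scatter. In particular $M_*=L_0$ in case (c).
\end{proof}

\section{A scattering criterion for general nonlinearities}\label{sec general}
Exponential weights remain useful when $f$ is not a polynomial. The positive pressure at low densities, which is present at the edges of any profile, pays for the negative pressure in its interior.

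\begin{proof}[Proof of Theorem \ref{thm3}]
We have $G(s)/s=\int_0^sP(\sigma)\sigma^{-2}\,d\sigma$. By \eqref{general cond} this is non-negative for $s\leq s_1$, and for $s>s_1$ it is at least
\begin{equation*}
\frac{\delta s_1^2}{2}-\frac{\delta s_1^5}{3s_2^3}>0.
\end{equation*}
Thus $G\geq0$, and all solutions are global and bounded in $H^1$. Define
\begin{equation*}
k:=\sqrt{2\delta}\,\Big(\frac{s_1}{s_2}\Big)^3,\qquad A(s):=\sqrt{\frac\delta2}\,s^2\,\mathbf{1}_{[0,s_1)}(s),\qquad B(s):=\int_0^sA(\sigma)\,d\sigma.
\end{equation*}
Fix $M>0$ and let $g_\pm(m)=e^{\mp k(m-M/2)}$. Since $\pt_xB(\rho)=A(\rho)\pt_x\rho$ almost everywhere, integration by parts gives
\begin{equation*}
\pm\int_\R g_\pm A(\rho)\pt_x\rho\,dx=k\int_\R g_\pm\rho B(\rho)\,dx.
\end{equation*}
Therefore
\begin{equation*}
\mQ_{g_\pm}(v)=\int_\R g_\pm\Big(\big(\pt_x\rho\mp A(\rho)\big)^2+R(\rho)\Big)\,dx,
\end{equation*}
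where
\begin{equation*}
R(s):=sP(s)+2ksB(s)-A(s)^2-\frac{k^2}6s^4.
\end{equation*}
We claim that $R\geq0$. For $s\notin[s_1,s_2]$ we use $B\geq0$ and $k^2\leq2\delta$ to get $R(s)\geq(\delta-\frac\delta2-\frac\delta3)s^4\geq0$. For $s\in[s_1,s_2]$ we have $A(s)=0$ and $B(s)=\frac13\sqrt{\delta/2}\,s_1^3$, so that
\begin{equation*}
\frac{R(s)}s\geq\Big(-\frac13+\frac23-\frac13\Big)\frac{\delta s_1^6}{s_2^3}=0.
\end{equation*}
As in Lemma \ref{weight1}, it follows that $g_++g_-$ is a coercive weight for $M$. Lemma \ref{L8} gives $u\in L^8_{t,x}(\R)$ and the decay in $L^\infty$. If $f'(0)=0$, then $f(s)=\mu_1s^2+O(s^3)$ and $P(s)=\frac23\mu_1s^3+O(s^4)$. Condition \eqref{general cond} forces $\mu_1>0$, and $u$ scatters by Lemma \ref{scattering}.
\end{proof}

\appendix
\section{Endpoint behaviour of the soliton mass}\label{app}
\begin{proposition}\label{mass curve}
Let $L$ be defined by \eqref{def L}.
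\begin{itemize}
\item[(i)] If $c_3<0$, or if $c_3=0$ and $c_2<0$, then all large $s$ are admissible and $L(s)\to0$ as $s\to\infty$.
\item[(ii)] If $c_1<0$, then all small $s>0$ are admissible and $L(s)\to\pi/\sqrt{-c_1}$ as $s\to0$.
\item[(iii)] If \eqref{competing} holds, then the admissible $s$ form a non-empty open interval, on which $L$ attains its minimum.
\end{itemize}
\end{proposition}

\begin{proof}
For $\tau\in[0,1]$ put
\begin{equation*}
D(s,\tau):=\frac{W(\tau s)-W(s)}{s^2}=-c_1(1-\tau^2)-c_2s(1-\tau^3)-c_3s^2(1-\tau^4).
\end{equation*}
Then $s$ is admissible if and only if $D(s,\tau)/(1-\tau)$ has a positive lower bound on $[0,1)$. In that case $L(s)=2\int_0^1D(s,\tau)^{-1/2}\,d\tau$, and $L$ is continuous at $s$.

In case (i) we have $D(s,\tau)\gtrsim s(1-\tau)$ for large $s$, which gives the claim. In case (ii) we have $D(s,\tau)=-c_1(1-\tau^2)(1+O(s))$ uniformly in $\tau$, and the claim follows from $\int_0^1(1-\tau^2)^{-1/2}d\tau=\pi/2$.

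Assume \eqref{competing}, and let $s_+$ be the largest zero of $W'(s)=s(2c_1+3c_2s+4c_3s^2)$. If $c_1\leq0$, then $W'<0$ on $(0,s_+)$, and we put $s_-=0$. If $c_1>0$, then $W$ first increases and then decreases to its negative minimum at $s_+$, and we let $s_-$ be the smallest positive zero of $W$. In both cases the admissible set is $(s_-,s_+)$.

Since $W'(s_+)=0$, the function $(W-W(s_+))^{-1/2}$ is not integrable near $s_+$. Fatou's lemma gives $L(s)\to\infty$ as $s\to s_+$. At the other endpoint there are three possibilities.
\begin{itemize}
\item If $c_1>0$, then $W^{-1/2}$ is not integrable near $0$, and Fatou's lemma gives $L(s)\to\infty$ as $s\to s_-$.
\item If $c_1=0$, then $D(s,\tau)\leq|c_2|s$, and again $L(s)\to\infty$.
\item If $c_1<0$, then $D(s,\tau)>-c_1(1-\tau^2)$ for small $s>0$ and all $\tau\in[0,1)$, because $c_2<0$. So $L(s)$ lies strictly below its limit $\pi/\sqrt{-c_1}$ at $s_-=0$.
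\end{itemize}
In each case the infimum of $L$ is attained inside $(s_-,s_+)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BenguriaLoss}
R.~D. Benguria and M.~Loss, Connection between the Lieb-Thirring conjecture for Schr\"odinger operators and an isoperimetric problem for ovals on the plane, \emph{Contemp. Math.} 362 (2004), 53--61.

\bibitem{BerestyckiLions}
H.~Berestycki and P.-L. Lions, Nonlinear scalar field equations. I. Existence of a ground state, \emph{Arch. Rational Mech. Anal.} 82 (1983), 313--345.

\bibitem{Bogomolnyi}
E.~B. Bogomol'nyi, The stability of classical solutions, \emph{Soviet J. Nuclear Phys.} 24 (1976), 449--454.

\bibitem{Cazenave}
T.~Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes in Mathematics 10, American Mathematical Society, 2003.

\bibitem{CGT}
J.~Colliander, M.~Grillakis and N.~Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 62 (2009), 920--968.

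\bibitem{CHVZ}
J.~Colliander, J.~Holmer, M.~Visan and X.~Zhang, Global existence and scattering for rough solutions to generalized nonlinear Schr\"odinger equations on $\R$, \emph{Commun. Pure Appl. Anal.} 7 (2008), 467--489.

\bibitem{Dodson2}
B.~Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, \emph{Adv. Math.} 285 (2015), 1589--1618.

\bibitem{Dodson1}
B.~Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=1$, \emph{Amer. J. Math.} 138 (2016), 531--569.

\bibitem{GinibreVelo}
J.~Ginibre and G.~Velo, Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations, \emph{J. Math. Pures Appl.} 64 (1985), 363--401.

\bibitem{KenigMerle}
C.~E. Kenig and F.~Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, \emph{Invent. Math.} 166 (2006), 645--675.

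\bibitem{KMV}
R.~Killip, J.~Murphy and M.~Visan, Scattering for the cubic-quintic NLS: crossing the virial threshold, \emph{SIAM J. Math. Anal.} 53 (2021), 5803--5812.

\bibitem{KOPV}
R.~Killip, T.~Oh, O.~Pocovnicu and M.~Visan, Solitons and scattering for the cubic-quintic nonlinear Schr\"odinger equation on $\R^3$, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 469--548.

\bibitem{LinStrauss}
J.-E. Lin and W.~A. Strauss, Decay and scattering of solutions of a nonlinear Schr\"odinger equation, \emph{J. Funct. Anal.} 30 (1978), 245--263.

\bibitem{Nakanishi1}
K.~Nakanishi, Energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2, \emph{J. Funct. Anal.} 169 (1999), 201--225.

\bibitem{Nakanishi2}
K.~Nakanishi, Remarks on the energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations, \emph{Tohoku Math. J.} 53 (2001), 285--303.

\bibitem{PlanchonVega}
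F.~Planchon and L.~Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 261--290.

\bibitem{TVZcombined}
T.~Tao, M.~Visan and X.~Zhang, The nonlinear Schr\"odinger equation with combined power-type nonlinearities, \emph{Comm. Partial Differential Equations} 32 (2007), 1281--1343.

\bibitem{TVZminimal}
T.~Tao, M.~Visan and X.~Zhang, Minimal-mass blowup solutions of the mass-critical NLS, \emph{Forum Math.} 20 (2008), 881--919.

\bibitem{Weinstein}
M.~I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, \emph{Comm. Math. Phys.} 87 (1983), 567--576.

\bibitem{ZLL}
L.~Zhang, B.~Liu and X.~Li, Dynamics at and below the ground-state mass for the focusing mass-critical gKdV equation, preprint, arXiv:2612.38846 (2026).

\end{thebibliography}

\end{document}
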